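\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\red}{\mathrm{red}}
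\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Complete moduli of Enriques surfaces over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compactify the moduli of Enriques surfaces with an ample divisor by a
proper stack over $\ZZ$ whose boundary points are semi log canonical
surfaces. We also show that Enriques surfaces have Kulikov models in every
residue characteristic, including two.
\end{abstract}

\maketitle

\section*{Introduction}

Schr\"oer \cite{Sch} classified the normal crossing Enriques surfaces in
characteristic two and proved that the d-semistable ones are smoothable. He
had in view complete moduli spaces for Enriques surfaces over $\Spec(\ZZ)$.
Such spaces need a statement in the opposite direction: every one-parameter
family must have a good limit. This paper supplies the limits and constructs
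the spaces.

\begin{thmA}
For every $d>0$, the stack of Enriques surfaces $X$ with an ample effective
divisor $D$ of degree $D^2=d$ is a dense open substack of an algebraic stack
$\overline{\cM}_d$ that is proper over $\ZZ$ and has finite diagonal. The
geometric points of $\overline{\cM}_d$ are pairs $(X,D)$ with $2K_X\sim0$,
$\chi(\O_X)=1$ and $D$ ample, such that $(X,\epsilon D)$ is semi log
canonical for small $\epsilon>0$. The coarse moduli space is a proper
algebraic space over $\ZZ$.
\end{thmA}

We do not address projectivity of the coarse space. The second result
explains the role of normal crossings. Throughout, $\mu_2$ acts on the
variables $x,y,z$ with weights $(1,1,1)$.

\begin{thmB}
Let $R$ be a complete discrete valuation ring with algebraically closed
residue field of characteristic $p>0$, and $X$ an Enriques surface over its
fraction field. After a finite extension of $R$, with uniformizer $\pi$, the
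surface $X$ extends to a proper flat algebraic space $\cX$ with
$2K_\cX\sim0$, which at each closed point is formally one of
$$
(x_1\cdots x_l=\pi),\ l\le3;\qquad (xy=\pi)/\mu_2;\qquad
(xy=z^2+a)/\mu_2,\ 0\ne a\in\pi R.
$$
If $X$ is an ordinary or supersingular Enriques surface in characteristic
two, only the first kind occurs. The closed fibre is then a smooth or a
d-semistable normal crossing Enriques surface.
\end{thmB}

Over the complex numbers, Theorem B goes back to Kulikov, Persson--Pinkham and
Morrison \cite{Kul,PP,Mo}. Theorem A is there a case of the work of Koll\'ar
and Xu \cite{KX}; see \cite{AEGS} for an explicit compactification in degree
two. Liedtke \cite{Li} constructed noncomplete moduli over $\ZZ$.

Earlier results on degenerations in positive residue characteristic assume
that a good model exists. This applies to the classifications of Nakkajima and
Chiarellotto--Lazda \cite{Na,CL}, and to the semistable minimal model program
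of Takamatsu and Yoshikawa \cite{TY}. It also applies to the properness
theorem of Arvidsson, Bernasconi and Patakfalvi \cite{ABP} over $\ZZ[1/30]$,
which is conditional on locally stable reduction.

There are two obstacles. The first is that minimal models can keep changing
under wild base change. We measure this by the weight function of
Kontsevich--Soibelman and Musta\c t\u a--Nicaise \cite{MN,NX}, taken over the
algebraic closure as in Temkin \cite{Te2}. Using a genus one fibration, we show
that valuations of minimal weight exist and form a bounded family. Two steps
are modelled on Langton's elementary transformations \cite{La} and on the
monodromy polynomial of Lehr and Matignon \cite{LM}.

The second obstacle is that limits might fail to be $S_2$. This happens for
stable threefolds \cite{Ko3}, and in characteristic two even terminal
threefolds need not be Cohen--Macaulay \cite{To}. For Enriques surfaces the
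Euler characteristic allows a defect of length at most one. We exclude it by
an obstruction that appears one order beyond Frobenius.

\section{Stable Enriques pairs}

We follow \cite{Ko1} for lc, dlt and slc singularities. A \emph{node} is a
local ring with completion $\ell[[x,y]]/(G)$, where $G$ has order two and its
quadratic part is not a scalar times a square. In characteristic two this
includes the \emph{inseparable nodes} $x^2+\beta y^2$, $\beta\notin\ell^2$.

\begin{definition}
A \emph{stable Enriques pair} $(X,D)$ over an algebraically closed field
consists of a connected projective slc surface $X$ and an ample effective
divisor $D$, subject to the following conditions. We have $\chi(\O_X)=1$, and
$\omega_X^{[2]}$ is invertible and numerically trivial. The divisor $D$
contains no lc centre of $X$, and its ideal is locally isomorphic to $\O_X$ or
$\omega_X$.
\end{definition}

A family of such pairs is a flat proper $\cX\to S$ with a flat subscheme
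$\cD$. We require that $\omega^{[2]}_{\cX/S}$ be invertible and commute with
base change, and that the ideal of $\cD$ be locally $\O_\cX$ or
$\omega_{\cX/S}$. Let $\cM_d$ be the stack of families with $D^2=d$, and
$\overline{\cM}_d\subset\cM_d$ the schematic closure of the locus where $X$ is
smooth.

\begin{lemma}\label{local}
Let $s$ be a closed point of an slc surface $S$ with $\omega_S^{[2]}$
invertible.
\begin{enumerate}
\item If $s$ is not an lc centre, it is smooth, or a hypersurface double point
(a rational double point, $xy=0$, or a pinch point), or formally
$(xy=z^{2n})/\mu_2$ or $(xy=0)/\mu_2$.
\item If $s$ is a Gorenstein lc centre, it is simple elliptic or
$F$-injective (in positive characteristic).
\end{enumerate}
\end{lemma}

\begin{proof}
We use the classification of lc surface pairs by dual graphs
\cite[\S3.3]{Ko1}, and that singularities with a linear graph are toric
\cite[\S2]{LN}. A klt point of index two has graph $[4]$ or
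$[3,2,\dots,2,3]$, which gives $(xy=z^{2n})/\mu_2$. Cusps are $F$-pure
\cite{MS}. This settles the normal points.

Otherwise $S$ arises from its normalization by gluing. Each branch $C$ of the
conductor is either identified with another branch or mapped with degree two
onto a smooth branch $C'$. In the second case, residues of sections of
$\omega_S$ have trace zero. They are therefore multiples of a generator of
$\omega_C$ by functions on $C'$. So the residues of sections of $\omega_S$ and
of $\omega_S^{[2]}$ have even order.

In (1) the normalization is plt with different $0$ or $1/2$, hence smooth or
$A_1$. One branch forces different $0$ and gives a pinch point. Two branches
have equal differents and give $xy=0$ or its quotient. In (2) the residues
have simple poles, so $S$ is a cycle of toric germs $A_i$ glued along branches
$C_j$. The exact sequence
$0\to\hat\O_{S,s}\to\bigoplus A_i\to\bigoplus\O_{C_j}\to k\to0$
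shows that Frobenius is injective on $H^2_\fm$.
\end{proof}

We use projective log resolutions of threefolds \cite{CP,CJS}, and the
following form of the minimal model program, valid in all residue
characteristics.

\begin{theorem}[{\cite[\S4]{TY}; compare \cite[Theorem 1.6]{HW}}]\label{mmp}
Let $(\cY,\Delta)$ be a $\QQ$-factorial dlt threefold, flat over an excellent
discrete valuation ring and projective over a quasiprojective scheme $Z$. If
$\lfloor\Delta\rfloor$ contains the support of the closed fibre, there is a
$(K_\cY+\Delta)$-minimal model program over $Z$, and it terminates.
\end{theorem}

\begin{proposition}\label{stack}
The stack $\cM_d$ is algebraic and of finite type over $\ZZ$, and
$\overline{\cM}_d$ has finite diagonal.
\end{proposition}

\begin{proof}
\emph{Boundedness.} The divisor $2D$ is Cartier. Let $T$ be the minimal
resolution of a component of the normalization of $X$, and $K_T+B\equiv0$ the
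pullback of $K_X$. Write the pullback of $2D$ as $L=\sum a_i\Gamma_i+Z$ with
$Z$ exceptional. Then $\sum a_i\le4d$, $L\cdot\Gamma_i\le4d$ and
$K_T\cdot\Gamma_i\le0$. By the Hodge index theorem and adjunction, the numbers
$\Gamma_i^2$, $K_T\cdot\Gamma_i$ and $p_a(\Gamma_i)$ are bounded in terms of
$d$. Hence so are $-Z^2=L^2-(\sum a_i\Gamma_i)^2$ and
$B\cdot L\le-\sum a_iK_T\cdot\Gamma_i$.

The cycle $Z$ is supported on ADE graphs and on the chains of Lemma
\ref{local}. On these, the coefficients are at most a constant times $-Z^2$.
Thus all multiplicities of $L$ are bounded. Near $L$, the divisor $B$ has
normal crossings, its reduced part is smooth, and its other coefficients are
at most $1/2$. So $(X,\epsilon D)$ is slc for some $\epsilon$ depending only
on $d$. By \cite[Theorem 1]{HK}, stable surface pairs with fixed coefficients
and volume are bounded, uniformly in the characteristic.

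\emph{Inversion of adjunction} (compare \cite{Pa}). Consider a family over a
discrete valuation ring whose closed fibre is a stable Enriques pair. Nodes
deform to nodes or regular points, so $\cX$ is demi-normal. We claim that its
normalization is lc for the boundary $\Delta$ consisting of the conductor and
$\cX_0+\epsilon\cD$. Take a log resolution, give its exceptional divisors
coefficient one, and apply Theorem \ref{mmp} over $\cX$. On the resulting
model, the log canonical divisor is the pullback of $K+\Delta$ minus an
exceptional divisor $N$, with $-N$ relatively nef. So $N\ge0$, and its support
is a union of fibres. If $N\ne0$, it meets the strict transform of $\cX_0$
along a curve. There the different has coefficient $>1$, which is impossible.

It follows that the constructible condition that $(X,\epsilon D)$ be slc is
open. The condition on $\omega^{[2]}$ is locally closed \cite{Ko2}, and the
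other conditions are open. So $\cM_d$ is algebraic of finite type. It also
follows that a family with smooth generic fibre is the log canonical model of
$(\cX,\cX_0+\epsilon\cD)$, hence is determined by its generic fibre. Thus the
diagonal of $\overline{\cM}_d$ is proper. Being affine, it is finite.
\end{proof}

\section{Weights of valuations}

From now on $R$ is as in Theorem B, with residue field $k$, fraction field $K$
and valuation $\val$. Let $\bar R$ be its integral closure in $\bar K$. We
freely enlarge $K$. We write $\pi$ for the current uniformizer and $\varpi^s$
for an element of valuation $s\in\QQ$. Fix an Enriques surface $X$ over $K$
and a generator $\omega$ of $H^0(X,2K_X)$.

A \emph{model} is a normal flat $R$-scheme of finite type with function field
$K(X)$. A \emph{divisor over $K$} is a component $E$ of the closed fibre of a
model, viewed as a valuation $v$ extending $\val$. Let $N$ be its
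multiplicity, $e$ a local equation, and $\theta$ a generator of the relative
dualizing sheaf at its generic point. The \emph{weight} is
$$
\wt(E)=\tfrac12\,v\bigl(\omega/(e^{N-1}\theta)^2\bigr).
$$

The reduced fibre theorem \cite{BLR}, \cite[Theorem 3.5.5]{Te1} says the
following. A morphism of finite presentation to an integral scheme, with
geometrically reduced generic fibre, becomes flat with geometrically reduced
fibres after an alteration of the base and a finite modification of the
source.

Let $\cV$ be the set of valuations of $\bar K(X)$ that extend $\val$ and have
residual transcendence degree two. By this theorem, each $v\in\cV$ is a
divisor of multiplicity one over some finite extension. The model is then
generically smooth along $v$, with a generator $\theta_v$ of the $2$-forms,
and $\wt(v)$ does not depend on the extension.

The weight is bounded below on $\cV$. Indeed, on each chart of a proper model,
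some $\pi^m\omega$ is a combination of products of differentials of regular
functions. We shall often use the following inequality. Suppose $v$ is centred
at a generic point of the closed fibre of a Gorenstein $R$-scheme birational
to $X$, possibly not normal, with dualizing generator $\theta$. Then
$\theta_v/\theta$ generates the conductor, so
\begin{equation}\label{cond}
\wt(v)\le\tfrac12\,v(\omega/\theta^2).
\end{equation}

\begin{lemma}\label{base}
If $v\in\cV$ restricts to the divisor $E$ over $K$, then $\wt(v)\le\wt(E)$.
Write $\pi=ue^N$. Equality holds if $p\nmid N$. It fails if $p\mid N$ and
$u|_E$ is a $p$-th power.
\end{lemma}

\begin{proof}
Let $v$ have multiplicity one over $R'=R[s]/(F)$, with $F$ Eisenstein of
degree $n=mN$. Adjoin $e'=e/s^m$ to $\O_E\otimes R'$. This gives the complete
intersection $\O_E[s,e']/(e-s^me',F/s^n)$. Its dualizing generator is
$s^{n-m}\theta$, which has the same value at $v$ as $e^{N-1}\theta$. Now apply
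\eqref{cond}. Equality holds exactly when the closed fibre is reduced at $v$,
and that fibre has equation $ue'^N=\mathrm{const}\ne0$.
\end{proof}

Fix a very ample line bundle on $X$. A function in $\bar K(X)$ has
\emph{degree} $\le\delta$ if it is a quotient of two sections of its
$\delta$-th power. Let $\cV_\delta$ be the set of $v\in\cV$ for which two
functions of degree $\le\delta$ have algebraically independent residues. Call
a subset of $\cV$ \emph{bounded} if it lies in some $\cV_\delta$. For
algebraically independent $f=(f_1,f_2)$, let $B(f)$ be the integral closure of
$\bar R[f_1,f_2]$ in $\bar K(X)$.

\begin{lemma}\label{gen}
The algebras $B(f)$ with $\deg f_i\le\delta$ are pulled back from finitely
many families of finite type. In particular they have module generators of
bounded degree.
\end{lemma}

\begin{proof}
Let $T$ be an irreducible variety of such pairs. After shrinking $T$ and
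passing to a finite cover, the algebras $B(f)\otimes\bar K$ form a family over
$T$. Extend it to a finite cover of the affine plane over a projective
$R$-model of $T$, and apply the reduced fibre theorem. Each point of a dense
open subset of $T$ lifts to an $\bar R$-point of the alteration. The pullback
along it is flat, with normal generic fibre and reduced closed fibre, so it is
$B(f)$. Conclude by noetherian induction.
\end{proof}

We now put $\cV_\delta$ into a single family. Embed $X\subset\PP^M$ so that
all the generators in Lemma \ref{gen}, and all functions of degree $\le\delta$,
are quotients of linear forms. For $v\in\cV_\delta$, choose coordinates that
are orthonormal for $v$. On the closure of $X$ in $\PP^M_{\bar R}$, the centre
of $v$ then lies in no hyperplane. Its local ring contains some $B(f)$ of
which $v$ is a component, so it is the valuation ring of $v$.

Compactify the orbit map from $\PGL_{M+1,K}$ to the Hilbert scheme over $R$,
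and apply de Jong's theorem \cite[Theorem 6.5]{dJ}. After enlarging $K$ we get
a projective strictly semistable pair $(\cS,Z)$ over $R$, a surjection
$g:\cS\setminus Z\to\PGL_{M+1,K}$, and a flat family in $\PP^M\times\cS$
extending the translates $gX$. Let $\cU\to\cS$ be its smooth locus. A point
$s\in(\cS\setminus Z)(\bar K)$ and a generic point $\eta$ of the closed fibre
of $\cU_s$ give an element $v_{s,\eta}\in\cV$. Every $v\in\cV_\delta$ arises
in this way from orthonormal coordinates.

Near $\eta$, let $Z$ have equation $z_1\cdots z_m$, with $\pi=z_1\cdots z_l$.
Then $\omega$ is $\prod z_i^{b_i}$ times a generator of
$\omega_{\cU/\cS}^{\otimes2}$. The exponents depend only on the stratum
$T\subset\cU$ through $\eta$. With $\gamma_i=\val z_i(s)$ we have
\begin{equation}\label{linear}
\wt(v_{s,\eta})=\tfrac12\textstyle\sum b_i\gamma_i .
\end{equation}

\begin{proposition}\label{attain}
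The weight attains its infimum on the set of all $v_{s,\eta}$.
\end{proposition}

\begin{proof}
There are finitely many strata. For each of them, every rational $\gamma$ with
$\gamma_i>0$ and $\gamma_1+\dots+\gamma_l=\val\pi$ occurs. The faces of this
polyhedron belong to the larger strata. A linear function that is bounded
below on a closed rational polyhedron attains its minimum at a rational point.
\end{proof}

\section{Using a genus one fibration to bound valuations}

Let $P$ be a point of codimension two in the reduced closed fibre of a model.
Suppose that this fibre is regular or a planar double point at $P$. Let
$\theta$ generate the dualizing sheaf at $P$. For $v\in\cV$ centred at $P$, put
$a(v)=v(\theta/\theta_v)$.

\begin{lemma}\label{node}
If the closed fibre is regular at $P$, then $a(v)>0$. If it has a node, then
$a(v)\ge0$. Otherwise $a(v)<0$ for some $v$.
\end{lemma}

\begin{proof}
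In the first case the model is smooth at $P$, because $k$ is perfect. In the
other cases it has an equation $G$ in a regular local ring with parameters
$\pi,x,y$. Enlarge $K$ so that $v$ has multiplicity one. At a node, the
functions $x/\pi$ and $y/\pi$ are $v$-integral. The equation $G/\pi^2$ defines
a model with the same generator $\theta$, whose closed fibre is a reduced
conic with at most a node. Repeat this. By Zariski's lemma, the centre of $v$
is eventually a generic or a regular point.

In the last case we may assume that $G\equiv x^2$ modulo $\pi$ and $(x,y)^3$.
For small $s>0$, use $x/\varpi^{3s}$, $y/\varpi^{2s}$ and $G/\varpi^{6s}$. The
new generator is $\varpi^s\theta$, and the argument for \eqref{cond} applies.
\end{proof}

The surface $X_{\bar K}$ has a genus one fibration $t:X\to\PP^1$. A half-fibre
is primitive in a unimodular lattice, so some divisor has degree two on the
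generic fibre \cite[Chapter V]{CD}. Its linear system gives a function $\xi_0$
with $[\bar K(X):\bar K(t,\xi_0)]=2$. This extension may be inseparable. The
normalization $Y\to\PP^1\times\PP^1$ is a flat double cover that agrees with
$X$ over the generic point of the $t$-line. Its dualizing sheaf is the pullback
of $\O(c,0)$ for some integer $c$.

Every $v\in\cV$ restricts to the Gauss valuation of $\bar K(t)$ after an
affine change of $t$. Such changes affect neither $c$ nor degrees, so we fix
one. Let $O$ be the Gauss valuation ring, and put
$V=\bar K(t)\oplus\bar K(t)\xi_0$. A lattice $\Lambda=Oe_1\oplus Oe_2$ in $V$
determines the Gauss valuation in $t$ and $e_1/e_2$. This has one or two
extensions in $\cV$. They have the same weight $\wt(\Lambda)$, since the
covering involution preserves $\omega$ up to sign.

After enlarging $K$, glue $\Lambda$ to the trivial bundle on $\PP^1_K$. This
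gives a vector bundle $\cE$ on $\PP^1_R$. Let $\cY$ be the normalization of
$\cP=\PP(\cE)$ in $K(X)$; we may assume that $\cY_0$ is reduced. The map
$\cY\to\cP$ is flat outside finitely many closed points. Write
$\cP_0=\mathbb F_n$. The $S_2$-hull of $\cY_0$ is then a flat double cover
$S\to\mathbb F_n$. Since the Picard group of $\cP$ injects into that of its
generic fibre, $K_S$ is the pullback of $c$ fibres.

Let $C$ be the generic fibre of $S\to\PP^1_k$. At its points, $\omega/\theta^2$
has no horizontal zeros or poles, so it is a constant times a unit. Hence for
$v$ centred at a closed point of $C$,
\begin{equation}\label{disc}
\wt(v)=\wt(\Lambda)+a(v).
\end{equation}

Let $b=2|c|+2$, and let $V_b\subset V$ consist of the elements whose two
coefficients are polynomials of degree $\le b$. Call $\Lambda$ \emph{balanced}
if $\Lambda\cap V_b$ generates it. Balanced lattices have bases in $V_b$, so
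their valuations form a bounded set.

\begin{lemma}\label{balance}
If $\Lambda$ is not balanced, then $C$ is singular over a rational point of
$\PP^1_{k(t)}$, and there is a balanced $\Lambda'$ with
$\wt(\Lambda')\le\wt(\Lambda)$.
\end{lemma}

\begin{proof}
The $2b+2$ sections of $\cE(b)$ reduce into a line subbundle. So $n\ge2b+2$,
and these sections vanish on the negative section $\Sigma\subset\mathbb F_n$.
Suppose that $S$ is generically regular along a curve over $\Sigma$. Its
strict transform $\Gamma$ on the minimal resolution of the normalization
satisfies $K\cdot\Gamma\le2|c|$ and $\Gamma^2\le-n/2$. Adjunction gives
$n\le4|c|+4$, a contradiction. So $C$ is singular over $\Sigma$.

Let $\Lambda'$ be generated by $\Lambda\cap V_b$; it is balanced. Choose a
basis of $\Lambda$ with $\Lambda'=\langle e_1,\varpi^re_2\rangle$. Put
$\Lambda_s=\langle e_1,\varpi^se_2\rangle$ and $q=e_1/e_2$, so that $\Sigma$ is
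$q=0$. At the singular point, $\cY$ has an equation $G=w^2+hw+f$ with
$h\in(\pi,q)$ and $f\in(\pi,q^2)$. For small $s>0$, the equation
$G/\varpi^{2s}$ is integral in $q/\varpi^s$ and $w/\varpi^s$, and it has the
same dualizing generator. So $\wt(\Lambda_s)\le\wt(\Lambda)$ by \eqref{cond}.
For $0\le s<r$ we have $\Lambda_s\cap V_b=\Lambda\cap V_b$, so the same
argument applies at $s$. It therefore suffices to show that
$s\mapsto\wt(\Lambda_s)$ is convex on $\QQ$.

Let $s_1<s_2$. Let $Q$ be the toric local ring at the node of the annulus
$s_1\le\val q\le s_2$, over the Gauss ring of a large $K$. It is a direct
summand of a regular ring of dimension two. So it splits off from its
normalization in $K(X)$, which we write as $Q\oplus\cN w$ with $\cN$ a
monomial fractional ideal. Let $\lambda$ be the affine function for which
$w/\varpi^{\lambda(s_i)}$ is a generator at $s_i$.

The coefficients of the equation $G=w^2+hw+f$ have no horizontal poles. Hence
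they have valuations $\ge\lambda(s)$ and $\ge2\lambda(s)$ on the whole
interval. Let $\theta$ be the Poincar\'e residue of $dt\,dq\,dw/(qG)$. The
norm of $\omega/\theta^2$ is a monomial times a unit, so the valuation
$\mu(s)$ of $\omega/\theta^2$ is affine in $s$. By \eqref{cond},
$\wt(\Lambda_s)\le\mu(s)/2-\lambda(s)$, with equality at $s_1$ and $s_2$.
\end{proof}

\begin{proposition}\label{dominate}
There is a $\delta$ with the following properties.
\begin{enumerate}
\item For each $v\in\cV$ there is $v'\in\cV_\delta$ with $\wt(v')\le\wt(v)$.
\item If $v$ has minimal weight, then either $v\in\cV_\delta$, or $v$ is centred
at a node of the closed fibre of some $B(f)$ with $\deg f_i\le\delta$, and
$a(v)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Lambda=\{e\in V\mid v(e)\ge0\}$. This is a lattice, because $v$ is a
divisor of multiplicity one over some $K$. Suppose first that
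$\wt(\Lambda)\le\wt(v)$. Lemma \ref{balance} then gives (1). For (2), apply
\eqref{disc} and Lemma \ref{node} to the balanced lattice.

So assume $\wt(v)<\wt(\Lambda)$. Then $v$ is centred at a singular point
$P\in C$ that is not a node. By the choice of $\Lambda$, the residue of
$\xi=e_1/e_2$ does not lie in $k(t)$. Let $q$ be its minimal polynomial and
$\ell$ the field it generates.

\emph{Step 1: $p=2$ and $P$ is a cusp.} Near $P$, the curve $C$ has an
equation $w^2+hw+f$ with $h\in(q)$ and $f\in(q^2)$. Adjoin $w/q$. Since
$\O_C/\O_{\PP^1}=\O(-2)$, we get a reduced double cover $C'$ of $\PP^1$ with
$h^0(\O_{C'})=\deg q$. Hence $\deg q=2$, and $C'=\PP^1_\kappa$ for a reduced
quadratic $k(t)$-algebra $\kappa$. If $\kappa\otimes\ell$ were reduced, $P$
would be a node. So $p=2$ and $\kappa=\ell=k(\sqrt t)$. Thus $P$ is an
ordinary cusp, at which $q$ has order two, and it is the only singular point
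of $C$.

By Lemma \ref{balance}, $\Lambda$ is balanced, so we may take $\xi$ of bounded
degree. By Lemma \ref{gen}, the model $\cY$ has near $P$ an equation
$G(t,w)=w^2+hw+f$ with $h,f\in R[t,\xi]$ and $w$ of bounded degree. The
function
$$
H=G_t^2-G_{tw}G_tG_w+G_{[tt]}G_w^2
$$
then has bounded degree. Here $G_{[tt]}$ is the divided second derivative. Up
to a constant factor, $H$ is unchanged by affine changes of $(t,w)$ and by
scaling $G$.

\emph{Step 2: comparison with a Weierstrass cubic.} The residue of $\xi$ is
not a square, so $\ell/k(\xi)$ is separable. Let $W$ be the unramified
extension, with residue field $\ell$, of the completed Gauss ring of $K(\xi)$.
The Weierstrass family is versal for the cusp. So $\hat\O_{\cY,P}$ is the
complete local ring of a normal Weierstrass cubic $\cW$ over $W$ with reduction
$y^2=x^3$. Divisors centred at $P$, and their numbers $a(v)$, depend only on
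this ring.

The minimal regular model of the generic fibre of $\cW$ has trivial dualizing
sheaf. Contracting the components that miss the origin gives a Weierstrass
cubic $\cW'$ \cite[\S9.4]{Liu}; the argument needs only that the generic fibre
is regular. Let $v'$ be the closed fibre of $\cW'$. Since $v$ has multiplicity
one and has its centre on a regular model, $a(v')\le a(v)<0$. So $v'$ is
centred at the cusp, $\wt(v')\le\wt(v)$, and
$$
x=\pi^{2j}x'+r_1,\qquad y=\pi^{3j}y'+\pi^{2j}r_2x'+r_3
$$
with $j>0$ and $r_1,r_3\in\pi W$. Comparing the coefficients of $x^2$ shows
that $r_2\in\pi W$ too.

\emph{Step 3: $v'$ is bounded.} Up to constants, $t$ and $w$ are formal
coordinates at $P$, and $t$ has order two on the cusp. Expand them in $x'$ and
$y'$. The terms of degree at least two are divisible by $\pi^{4j}$. So an
affine change over the fraction field of $W$ turns $(t,w)$ into coordinates
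$(t',w')\equiv(x',y')$ modulo $\pi$. It turns $G$ into a constant times an
integral polynomial $G'(t',w')$ that reduces to the equation of $\cW'_0$.

On a Weierstrass cubic in characteristic two, the expression $H$ has a pole of
order $8$ at the origin, coming from the term $x'^4$. So $\xi$ and a constant
multiple $H'$ of $H$ have independent residues at $v'$. This proves (1).

If $v$ has minimal weight, its centre on $\cW'_0$ is the generic point or the
singular point. Hence $v$ has a centre on $\Spec W[t',w']/(G')$. Along its
closed fibre, this scheme is normal and quasifinite over $W[H']$. By Zariski's
main theorem it agrees there with $B(\xi,H')$, up to the unramified base change
to $W$. Lemma \ref{node} now gives (2).
\end{proof}

By Propositions \ref{attain} and \ref{dominate}, the weight attains its minimum
on $\cV$. We rescale $\omega$ so that \emph{the minimum is zero}, and write
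$\cV^0$ for the set of minimizers. By Lemma \ref{base}, every divisor over
every finite extension has weight $\ge0$.

\section{Inseparable nodes and Tsen's theorem}

\begin{proposition}\label{bounded}
The set $\cV^0$ is bounded.
\end{proposition}

\begin{proof}
Suppose that $v_n\in\cV^0\setminus\cV_n$ for all $n$. By Proposition
\ref{dominate}, we may assume that $v_n$ is centred at a node $P_n$ of
$B_n=B(f_n)$, with $f_n$ of bounded degree and $a(v_n)=0$.

Let $R^*$ be the ultrapower of $\bar R$ for a nonprincipal ultrafilter. It is
a valuation ring with algebraically closed fraction field. By Lemma \ref{gen},
the $B_n$ define a flat $R^*$-algebra $B$ of finite presentation. The $P_n$ are
generic points of the singular loci of the closed fibres, so they define a
node $P$ of the closed fibre of $B$. Any data of finite presentation over $R^*$
specialize to $\bar R$ for almost all $n$.

Choose $u\in B$ whose residue at $P$ is a separating variable. Let $W$ be the
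strict henselization of the Gauss ring in $u$ over $R^*$, and let $W_n$ be its
analogue over $\bar R$. The strict henselization of $B$ at $P$ has the form
$W\{x,y\}/(G)$, where braces denote henselization at the origin.

It suffices to find an element $\zeta$ of its fraction field whose
specializations $\zeta_n$ have residue transcendental over $k(u)$ at $v_n$.
Indeed, take a nontrivial relation $\sum a_i\zeta^i=0$ with $a_i\in B$. Some
ratio $a_i/a_j$ then has transcendental residue as well. It has bounded degree,
as does $u$, and this is a contradiction.

If the node is separable, we may take $G=xy-c$. The proof of Lemma \ref{node}
shows that $v_n$ is monomial, and a constant multiple of $x$ will do. So let
$p=2$, and let the reduction of $G$ have quadratic part $x^2+\beta y^2$, with
$\beta$ not a square.

Follow the proof of Lemma \ref{node} for $v_n$. The residue field of $W_n$ has
degree two over its squares. So each conic that occurs is smooth or has a
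rational vertex of the same shape. We obtain $c\in W_n^2$ and $e>0$ such that
\begin{equation}\label{centre}
\val G(c)\ge2e,\qquad\val\nabla G(c)\ge e.
\end{equation}
Moreover the two coordinates of $((x,y)-c)/\varpi^e$ are $v_n$-integral, and
one of them has transcendental residue. We suppress $n$ from the notation. It
remains to find a point of $W^2$ that specializes to $c$ modulo $\varpi^e$.

\emph{A first approximation.} Let $\partial=d/du$. Differentiating $G(c)$ and
using \eqref{centre} gives $\val(\partial G)(c)\ge e$. Since $\partial\beta$ is
a unit, $W\{x,y\}/(G,\partial G)$ is free of rank four over $W$. So each
coordinate of $c$ agrees, modulo $\varpi^{e/4}$, with a root $\alpha$ of a
monic quartic over $W$.

The field $\operatorname{Frac}W$ is defectless \cite{Ku}, with divisible value
group. So the integral closure of $W$ in a finite extension has a basis
$1,\tau,\dots,\tau^{2^i-1}$, where $\tau^{2^i}\equiv u$. This basis stays
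orthonormal after specialization. Hence the coefficient of $1$ in $\alpha$ is
a best approximation of $\alpha$ in $W_n$. We get $c_0\in W^2$ with
$\val(c_0-c)\ge e/4$.

\emph{Improving it.} The quadratic part of $G$ is anisotropic modulo the
maximal ideal. So \eqref{centre} gives
\begin{equation}\label{aniso}
\val G(c')=2\val(c'-c)\qquad\text{if }0<\val(c'-c)<e.
\end{equation}
Suppose $\val(c_0-c)\ge s$ with $0<s\le e$. Let $Q$ be the quadratic Taylor
polynomial of $G$ at $c_0$. Its constant term has valuation $\ge2s$, and its
linear terms have valuation $\ge s$. The field $\operatorname{Frac}W$ has
transcendence degree one over an algebraically closed field. By Tsen's
theorem, the conic $Q=0$ has a rational point $c_1$. By anisotropy, $c_1$ is
affine and $\val(c_1-c_0)\ge s$. So $\val G(c_1)\ge3s$, and \eqref{aniso} gives
$\val(c_1-c)\ge\min(e,3s/2)$. Four such steps lead from $e/4$ to $e$.
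\end{proof}

\section{One base change suffices}

An \emph{snc model} is a projective regular model $\cY$ whose generic fibre
maps to $X$, and on which $\cY_0$ and $\dv(\omega)$ together have simple normal
crossing support. Here $\dv(\omega)$ is the divisor of $\omega$ as a section of
$2(K_\cY+\cY_{0,\red}-\cY_0)$. It is effective.

The weight of a divisor $v$ is a positive multiple of its log discrepancy for
$(\cY,\cY_{0,\red})$, plus $v(\dv\omega)/2$. So the divisors of weight zero
are the monomial ones along the strata not contained in $\dv(\omega)$. We call
these strata \emph{essential}. The monomial valuations along them form a
compact set for pointwise convergence, the skeleton of \cite{MN}.

\begin{theorem}\label{stable}
After a finite extension of $K$, every $v\in\cV^0$ restricts to a divisor of
weight zero over $K$.
\end{theorem}

\begin{proof}
Choose $\delta$ with $\cV^0\subset\cV_\delta$, and $K$ over which
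$\cU\to\cS$ is defined. Write $v=v_{s,\eta}$, using orthonormal coordinates,
with stratum $T$ and position $\gamma$. The function \eqref{linear} is
nonnegative and vanishes at an interior point. So all $b_i$ are zero.

Let $\gamma'$ be any rational position for $T$, and let $K'$ be obtained by
adjoining a root of $\pi$ that clears its denominators. The coordinates
$z_i/\varpi^{\gamma_i'}$, taken as units, define a smooth $R'$-scheme
$\cS'\to\cS$ with irreducible closed fibre. The stratum $T$ gives a component
$\tilde v$ of the closed fibre of $\cU\times_\cS\cS'$.

This is a divisor of weight zero for $X$ over the function field of $\cS'$. So
it is monomial on the pullback of an snc model over $R'$. It is therefore
pulled back from some $v_{\gamma'}\in\cV^0$ of multiplicity one over $K'$. On
$K(X)$, the valuation $v_{\gamma'}$ is the restriction of the monomial
valuation along $T$ with weights $\gamma'$. In particular it depends
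continuously on $\gamma'$.

We claim that $v_\gamma=v$. For $\gamma'=\gamma$, the point $s$ lifts to
$\cS'$. Since $\eta$ lies in no hyperplane, neither does the centre of
$\tilde v$. So the coordinates given by $g$ are orthonormal for $\tilde v$. The
same holds for constant coordinates $g_0$ that are orthonormal for $v_\gamma$.
Thus $gg_0^{-1}$ extends over the generic point of $\cS'_0$ as a map to
$\PGL_{M+1}$. It extends over all of $\cS'$, because the target is affine. The
family is therefore constant over $\cS'$, and the claim follows.

If the denominators of $\gamma'$ are prime to $p$, then $v_{\gamma'}$ has
multiplicity prime to $p$ over $K$. By Lemma \ref{base} it has weight zero over
$K$. Such $\gamma'$ are dense, and the skeleton over $K$ is closed. So it
contains the restriction of $v$.
\end{proof}

\section{Frobenius and depth}

\begin{theorem}\label{cm}
Let $\cX$ be a projective model with generic fibre $X$ and reduced closed
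fibre. If $(\cX,\cX_0)$ is lc and $2K_\cX\sim0$, then $\cX$ is Cohen--Macaulay.
\end{theorem}

\begin{proof}
In codimension one, $\cX_0$ has at most nodes \cite[Theorem 2.31]{Ko1}. Its
$S_2$-hull $S$ is slc, with $\omega_S^{[2]}\simeq\O_S$. The map $S\to\cX_0$ is
bijective, by Grothendieck's connectedness theorem. A nonzero section of
$\omega_S$ has constant square, so it is a generator. Hence $\chi(\O_S)\le2$,
whereas $\chi(\O_{\cX_0})=1$.

Suppose that $S\ne\cX_0$. Then $\O_S/\O_{\cX_0}$ has length one, and $\omega_S$
has a generator whose square is the given trivialization. Let $O$, $A'=O/\pi$
and $A$ be the complete local rings of $\cX$, $\cX_0$ and $S$ at the bad point.
The conductor is $\fc=\fm_{A'}$. We have $A'=k+\fc$ and $A/\fc=k[y]/(y^2)$.

\emph{Step 1: two cyclic modules.} Let $U$ be the punctured spectrum of $O$,
and $L=\omega_O|_U$. Then $L$ is invertible and $L^2=\O_U$. The modules
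$M=H^1(U,\O)$ and $M'=H^1(U,L)$ have finite length and are Matlis dual. As
$M[\pi]=A/A'=k$, both are isomorphic to $R/\pi^j$ for some $j\ge1$. Every
element of $\fc$ lifts to their common annihilator.

Choose a generator $\tau$ of $\omega_A$. Generators of $M$ and $M'$ then give
nonzero classes $m_0,n_0\in H^2_\fm(A)$. By duality, $n_0$ spans the orthogonal
of $A'\subset A$. So its annihilator is $\fc$, and $An_0$ is the full
$\fc$-torsion of $H^2_\fm(A)$. Likewise $m_0$ spans the orthogonal of the image
of $\omega_O\to A\tau$. This image has colength one and contains $\fc\tau$.
There are two cases.
\begin{enumerate}
\item[(a)] The image contains a generator. Then $\omega_O$ is free. Taking
$\tau$ in the image, we get the image $A'\tau$ and $km_0=kn_0$.
\item[(b)] The image is $\fm_A\tau$. Then $m_0$ spans the socle.
\end{enumerate}
In both cases, if $d_0\tau$ is not in the image, then
\begin{equation}\label{not}
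d_0n_0\notin km_0 .
\end{equation}

\emph{Step 2: squaring a cocycle.} Cover the $\pi$-adic completion $\hat U$ by
two affine open sets. We have $H^0(\hat U,\O)=O$. The torsion submodules of
$H^1(\hat U,\O)$ and $H^1(\hat U,L)$ are $M$ and $M'$. Let $n$ be a \v Cech
cocycle generating $M'$, and write $\pi^jn=d_1-d_2$. Then $d_1$ and $d_2$
reduce to one element $d_0\tau$, which is not in the image of $\omega_O$. The
identity
$$
d_1^2-d_2^2=\pi^j(\pi^jn^2+2d_2n)
$$
shows that the class of $\pi^jn^2+2d_2n$ is torsion. If $\pi^j$ does not divide
$2$, divide by $2$ and reduce modulo $\pi$. This contradicts \eqref{not}. Hence
$p=2$, the element $b=2/\pi^j$ lies in $R$, and
$$
\nu=n^2+bd_2n
$$
has its class in $M$. Reducing modulo $\pi$, we find that Frobenius satisfies
$F(n_0)\in An_0$.

Thus $F(yn_0)=0$, and $A$ is not $F$-injective. Nor is $A$ simple elliptic.
Such a singularity is a cone \cite{Hi}, and Frobenius is injective on the
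negative degrees of $H^2_\fm(A)$. So the $F$-stable module $An_0$ would lie in
degree zero, which has length one. By Lemma \ref{local}, the point is not an lc
centre, and $A=k[[x,y,z]]/(f)$ is a double point.

\emph{Step 3: the equation.} Choose coordinates with $\fc=(x,y^2,z)$. In the
local cohomology of $k[[x,y,z]]$, the module $An_0$ is generated by
$1/(xy^2z)$, and $F$ acts as $f$ times squaring. So
$f\in(x^2,y^4,z^2,xy^2z)$. After possibly exchanging $x$ and $z$, the equation
is
\begin{equation}\label{eq}
z^2=\alpha x^2+\beta y^4+\gamma xy^2z .
\end{equation}
Take the covering $U_1=\{y\ne0\}$, $U_2=\{x\ne0\}$. Rescaling $\tau$ and
changing $n$ by a coboundary, we may assume that $n$ reduces to $z\tau/(xy^2)$.
The unit $\varepsilon=\tau^2$ is a square in $A$, and all squares lie in $A'$.

\emph{Step 4: the secondary obstruction.} We claim that $\alpha,\beta\in A'$.
Let $g\in O$ annihilate $M$ and $M'$. Write $gn=c_1-c_2$ and $g\nu=r_1-r_2$.
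Then $e=\pi^jc_i-gd_i$ does not depend on $i$, and $bgd_2=2c_2-be$. Therefore
$$
g^2\nu=(c_1-c_2)(c_1+c_2-be)=(c_1^2-bec_1)-(c_2^2-bec_2).
$$
So $c_i^2-bec_i-gr_i$ is a global function on $\hat U$, and its reduction lies
in $A'$.

Let $g$ lift $y^2$, and denote reduction by a bar. Then $gn$ reduces to
$z\tau/x$, so $\bar c_1\in A\tau$. Also $\bar e\in\fc\tau$. It follows that
$y^2\bar r_1\in A'$. On the other hand, \eqref{eq} gives
$$
y^2\bar\nu=\varepsilon\Bigl(\frac{\alpha}{y^2}+\frac{\beta y^2}{x^2}
+(\gamma+bd_0)\frac zx\Bigr).
$$
Hence $\bar r_1\in\varepsilon\alpha/y^2+A$, and so $\alpha\in A'$. Now let $g$
lift $x$. In the same way $\bar c_2\in A\tau$, $x\bar r_2\in A'$ and
$\bar r_2\in\varepsilon\beta/x+A$. So $\beta\in A'$.

Replace $z$ by $z+\sqrt{\alpha(0)}\,x+\sqrt{\beta(0)}\,y^2$. Equation
\eqref{eq} then says that $z^2\in(x,y^2,z)^3$. For the weights $(2,1,3)$, it
has order $6=2+1+3$. Adjunction on the weighted blowing-up shows that the point
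is an lc centre of $S$. This is a contradiction.
\end{proof}

By duality, $\omega_\cX$ is also Cohen--Macaulay, and it restricts to
$\omega_{\cX_0}$. Consider a point where $\cX_0$ is one of the two
$\mu_2$-quotients in Lemma \ref{local}. Lift the algebra structure of
$\O_{\cX_0}\oplus\omega_{\cX_0}$ to $\O_\cX\oplus\omega_\cX$. This gives an
equivariant deformation of the hypersurface. By the equivariant Morse lemma,
$\cX$ is formally
\begin{equation}\label{form}
(xy=\Phi(z^2))/\mu_2,\qquad \Phi\in R[[z^2]].
\end{equation}

\section{Stable limits and Kulikov models}

Assume that $K$ is as in Theorem \ref{stable}. Let $\cY$ be an snc model, and
run the minimal model program for $K_\cY+\cY_{0,\red}$. Every contracted curve
lies in $\dv(\omega)$, so the generic points of the essential strata are not
affected. At the end $\dv(\omega)$ is nef. The generic fibre is then $X$. So
$\dv(\omega)$ is vertical, and it misses some component of the closed fibre.
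Hence it vanishes. We obtain a $\QQ$-factorial dlt model $\cY^{\min}$ with
$2(K+\cY^{\min}_{0,\red})\sim2\cY_0^{\min}$. Its components are the components
of weight zero of $\cY$.

\begin{proof}[Proof of Theorem A]
By Proposition \ref{stack}, it suffices to extend a smooth pair $(X,D)$ over a
finite extension of a complete discrete valuation ring with algebraically
closed residue field. We first find a Cohen--Macaulay model $\cX$ with
$2K_\cX\sim0$, on which the closure $\cD$ of $D$ is ample and
$(\cX,\cX_0+\epsilon\cD)$ is lc. In residue characteristic zero this is known
\cite{KX}. So let $p>0$.

Choose $\cY$ so that the closure of $D$ contains no stratum. Then $\cD$
contains no lc centre of $\cY^{\min}$. Continue the minimal model program with
$\epsilon\cD$ added to the boundary, for small $\epsilon$. This makes $\cD$ nef
and does not change the generic fibre.

The $S_2$-hull of the reduced closed fibre, with the different, is an slc pair
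whose log canonical divisor is $\QQ$-linearly equivalent to $\epsilon\cD$. A
nef log canonical divisor on an slc surface is semiample \cite{Ta}. The hull
maps to the closed fibre by a universal homeomorphism, so $\cD$ is semiample on
both fibres. Therefore it is semiample over $R$ \cite{CT,Wi}.

Take its ample model. Enlarge $K$ and normalize so that the closed fibre
becomes reduced, and call the result $\cX$. By Lemma \ref{base}, its components
have weight zero. So $2K_\cX\sim0$. The pair $(\cX,\cX_0)$ is lc, because all
weights are nonnegative. By Theorem \ref{stable}, its lc places restrict to lc
places over the original field, so their centres do not lie in $\cD$. By
Theorem \ref{cm}, $\cX$ is Cohen--Macaulay.

Thus $(\cX_0,\epsilon\cD_0)$ is slc for small $\epsilon$. It remains to check
the ideal of $\cD$. At a closed point of $\cD$, the scheme $\cX$ is a
hypersurface or has the form \eqref{form}, and $\cD$ gives a torsion line
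bundle on the punctured spectrum. The punctured spectrum of a three-dimensional
complete intersection has torsion free Picard group \cite[Theorem 1.1.3]{CS}.
So the ideal of $\cD$ is locally $\O_\cX$ or $\omega_\cX$.

Hence $\overline{\cM}_d$ is proper. Each of its points is such a limit, so it
satisfies $2K\sim0$. The coarse space exists by \cite{KM}.
\end{proof}

\begin{proof}[Proof of Theorem B]
We proceed in three steps.

\emph{Step 1: a reduced dlt model.} At the generic point of an essential
stratum of $\cY$, write $\pi=u\prod e_i^{N_i}$. Suppose that $p$ divides all
$N_i$, and that $u$ is a $p$-th power on the stratum. Apply Lemma \ref{base} to
the exceptional divisor of the blowing-up of the stratum. It yields a negative
weight, which is impossible. So $\cY$ is log smooth over $R$ on an open set
$\cY^\circ$ that contains these generic points and misses $\dv(\omega)$.

After a finite extension, a projective log blowing-up $\cW$ of $\cY^\circ$ is
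strictly semistable \cite[Theorem 1.8]{Sa}. Extend $\cW$ to an snc model $\cY'$
dominating $\cY$. By Theorem \ref{stable}, every component of weight zero of
$\cY'$ has its centre in $\cY^\circ$. So it meets $\cW$ and has multiplicity
one. Thus $\cX=\cY'^{\min}$ is a dlt model with reduced closed fibre and
$2K_\cX\sim0$. It is Cohen--Macaulay by Theorem \ref{cm}.

\emph{Step 2: the double curves.} Since the pair is dlt, it has simple normal
crossings at the generic points of its lc centres. In particular there are no
pinch points. At any other point of a double curve, Lemma \ref{local} shows
that $\cX$ is $xy=\pi g(z)$, or the quotient of this by $\mu_2$, where
$\pi\nmid g$. The component $x=\pi=0$ is $\QQ$-Cartier. If $g$ were not a unit,
this component would meet the divisor $y=g=0$ in a single point. So $g$ is a
unit.

\emph{Step 3: isolated singularities.} The remaining singularities of $\cX_0$
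are rational double points, and points \eqref{form} where we may take $\Phi$ to
be a monic polynomial. Since $X$ is smooth, $\Phi$ has distinct nonzero roots
$a_i$. Enlarge $K$ so that these roots are rational and the rational double
points have a simultaneous resolution \cite{Ar2}. Blowing up the divisors
$x=z^2-a_i=0$ in turn is a small modification, with charts
$(xy=z^2-a_i)/\mu_2$. These local modifications glue to an algebraic space
\cite{Ar1}.

The base change creates toric singularities along the double curves. On the
canonical $\mu_2$-stack they are resolved crepantly by blowing up components of
the closed fibre \cite{Ha}. This restores the charts of Step 2, and gives the
required model.

Finally, ordinary and supersingular Enriques surfaces have $K_X\sim0$. So
$\omega$ is, up to a unit, the square of a $2$-form. This form generates
$\omega_\cX$, and no point of index two occurs. The closed fibre is then the
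fibre of a semistable family, with $K\sim0$ and $\chi=1$. Hence it is smooth,
or a d-semistable normal crossing Enriques surface in the sense of \cite{Sch}.
\end{proof}

\begin{thebibliography}{AEGS}

\bibitem[AEGS]{AEGS} V. Alexeev, P. Engel, D. Z. Garza, L. Schaffler, Compact moduli of Enriques surfaces of degree 2, Nagoya Math. J. 259 (2025).
\bibitem[Ar1]{Ar1} M. Artin, Algebraization of formal moduli II, Ann. of Math. 91 (1970).
\bibitem[Ar2]{Ar2} M. Artin, Algebraic construction of Brieskorn's resolutions, J. Algebra 29 (1974).
\bibitem[ABP]{ABP} E. Arvidsson, F. Bernasconi, Zs. Patakfalvi, On the properness of the moduli space of stable surfaces over $\ZZ[1/30]$, Moduli 1 (2024).
\bibitem[BLR]{BLR} S. Bosch, W. L\"utkebohmert, M. Raynaud, Formal and rigid geometry IV, Invent. Math. 119 (1995).
\bibitem[CT]{CT} P. Cascini, H. Tanaka, Relative semi-ampleness in positive characteristic, Proc. London Math. Soc. 121 (2020).
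\bibitem[CS]{CS} K. \v Cesnavi\v cius, P. Scholze, Purity for flat cohomology, Ann. of Math. 199 (2024).
\bibitem[CL]{CL} B. Chiarellotto, C. Lazda, Combinatorial degenerations of surfaces and Calabi--Yau threefolds, Algebra Number Theory 10 (2016).
\bibitem[CJS]{CJS} V. Cossart, U. Jannsen, S. Saito, Desingularization: invariants and strategy, Lecture Notes in Math. 2270, 2020.
\bibitem[CP]{CP} V. Cossart, O. Piltant, Resolution of singularities of arithmetical threefolds, J. Algebra 529 (2019).
\bibitem[CD]{CD} F. Cossec, I. Dolgachev, Enriques surfaces I, Birkh\"auser, 1989.
\bibitem[dJ]{dJ} A. J. de Jong, Smoothness, semi-stability and alterations, Publ. Math. IH\'ES 83 (1996).
\bibitem[HK]{HK} C. Hacon, S. Kov\'acs, On the boundedness of slc surfaces of general type, Ann. Sc. Norm. Super. Pisa 19 (2019).
\bibitem[HW]{HW} C. Hacon, J. Witaszek, On the relative minimal model program for threefolds in low characteristics, arXiv:1909.12872.
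\bibitem[Ha]{Ha} U. Hartl, Semi-stability and base change, Arch. Math. 77 (2001).
\bibitem[Hi]{Hi} M. Hirokado, Deformations of rational double points and simple elliptic singularities in positive characteristic, Osaka J. Math. 41 (2004).
\bibitem[KM]{KM} S. Keel, S. Mori, Quotients by groupoids, Ann. of Math. 145 (1997).
\bibitem[Ko1]{Ko1} J. Koll\'ar, Singularities of the minimal model program, Cambridge, 2013.
\bibitem[Ko2]{Ko2} J. Koll\'ar, Hulls and husks, arXiv:0805.0576.
\bibitem[Ko3]{Ko3} J. Koll\'ar, Families of stable 3-folds in positive characteristic, \'Epijournal G\'eom. Alg\'ebrique 7 (2023).
\bibitem[KX]{KX} J. Koll\'ar, C. Xu, Moduli of polarized Calabi--Yau pairs, Acta Math. Sin. 36 (2020).
\bibitem[Ku]{Ku} F.-V. Kuhlmann, Elimination of ramification I: the generalized stability theorem, Trans. Amer. Math. Soc. 362 (2010).
\bibitem[Kul]{Kul} V. Kulikov, Degenerations of K3 surfaces and Enriques surfaces, Math. USSR Izv. 11 (1977).
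\bibitem[La]{La} S. Langton, Valuative criteria for families of vector bundles on algebraic varieties, Ann. of Math. 101 (1975).
\bibitem[LN]{LN} Y. Lee, N. Nakayama, Simply connected surfaces of general type in positive characteristic via deformation theory, Proc. London Math. Soc. 106 (2013).
\bibitem[LM]{LM} C. Lehr, M. Matignon, Wild monodromy and automorphisms of curves, Duke Math. J. 135 (2006).
\bibitem[Li]{Li} C. Liedtke, Arithmetic moduli and lifting of Enriques surfaces, J. reine angew. Math. 706 (2015).
\bibitem[Liu]{Liu} Q. Liu, Algebraic geometry and arithmetic curves, Oxford, 2002.
\bibitem[MS]{MS} V. Mehta, V. Srinivas, Normal $F$-pure surface singularities, J. Algebra 143 (1991).
\bibitem[Mo]{Mo} D. Morrison, Semistable degenerations of Enriques' and hyperelliptic surfaces, Duke Math. J. 48 (1981).
\bibitem[MN]{MN} M. Musta\c t\u a, J. Nicaise, Weight functions on non-Archimedean analytic spaces and the Kontsevich--Soibelman skeleton, Algebr. Geom. 2 (2015).
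\bibitem[Na]{Na} Y. Nakkajima, Liftings of simple normal crossing log K3 and log Enriques surfaces in mixed characteristics, J. Algebraic Geom. 9 (2000).
\bibitem[NX]{NX} J. Nicaise, C. Xu, The essential skeleton of a degeneration of algebraic varieties, Amer. J. Math. 138 (2016).
\bibitem[Pa]{Pa} Zs. Patakfalvi, On the projectivity of the moduli space of stable surfaces in characteristic $p>5$, arXiv:1710.03640.
\bibitem[PP]{PP} U. Persson, H. Pinkham, Degeneration of surfaces with trivial canonical bundle, Ann. of Math. 113 (1981).
\bibitem[Sa]{Sa} T. Saito, Log smooth extension of a family of curves and semi-stable reduction, J. Algebraic Geom. 13 (2004).
\bibitem[Sch]{Sch} S. Schr\"oer, Logarithmic deformations of normal crossing Enriques surfaces in characteristic two, arXiv:math/0005075.
\bibitem[TY]{TY} T. Takamatsu, S. Yoshikawa, Minimal model program for semi-stable threefolds in mixed characteristic, J. Algebraic Geom. 32 (2023).
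\bibitem[Ta]{Ta} H. Tanaka, Abundance theorem for semi log canonical surfaces in positive characteristic, Osaka J. Math. 53 (2016).
\bibitem[Te1]{Te1} M. Temkin, Stable modification of relative curves, J. Algebraic Geom. 19 (2010).
\bibitem[Te2]{Te2} M. Temkin, Metrization of differential pluriforms on Berkovich analytic spaces, arXiv:1410.3079.
\bibitem[To]{To} B. Totaro, Terminal 3-folds that are not Cohen--Macaulay, arXiv:2407.02608.
\bibitem[Wi]{Wi} J. Witaszek, Relative semiampleness in mixed characteristic, Duke Math. J. 173 (2024).

\end{thebibliography}

\end{document}
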